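\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Eb}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\V}{\mathcal V}
\newcommand{\Lg}{\mathcal L}
\newcommand{\Sg}{\mathcal S}
\newcommand{\Dg}{\mathcal D}
\newcommand{\A}{\mathscr A}
\newcommand{\Co}{\mathscr C}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Brownian particle in a long-range incompressible flow:\\ the Alder--Wainwright scaling argument is a lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
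\noindent We consider a Brownian particle in $\R^d$, $d\ge2$, driven by a divergence-free Gaussian field with correlations of order $|x|^{-2(1-\alpha)}$. The field is static or solves a fractional stochastic heat equation. For static and slowly evolving fields, scaling arguments predict a mean square displacement of order $t^{2/(2-\alpha)}$. Armstrong, Bou-Rabee and Kuusi \cite{ABK26} proved this for static fields and small $\alpha$. We prove that the predicted exponent is a lower bound in every dimension and for every $\alpha\in(0,1)$. For static fields and for the standard stochastic heat equation, the bound holds at all large times, up to one logarithm. It comes from an inequality which is valid for stationary incompressible flows without any Gaussian, Markov or mixing assumption. The same method applies to one-dimensional conservative dynamics with a product invariant measure and a nonlinear flux, Hamiltonian chains included. There it shows that correlations spread at least at the Kardar--Parisi--Zhang rate $t^{2/3}$ along a sequence of times. The matching upper bounds are not proved.
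\end{abstract}

\section{Introduction and main results}

Let $d\ge2$, let $B$ be a standard Brownian motion in $\R^d$, and let $X$ solve
\begin{equation}\label{sde}
\ud X(t)=\omega_t(X(t))\ud t+\sqrt2\ud B(t),\qquad X(0)=0 .
\end{equation}
The environment $\omega$ is a centred Gaussian vector field, independent of $B$, with covariance
\begin{equation}\label{cov}
\Eb[\omega_t(x)\otimes\omega_r(y)]=\int_{\R^d}e^{\iota p\cdot(x-y)}\,e^{-m(p)|t-r|}\Big(\mathbf I-\frac{p\otimes p}{|p|^2}\Big)\frac{\widehat V(p)}{|p|^{d-2+2\alpha}}\ud p .
\end{equation}
Here $\alpha\in(0,1)$. The cut-off $\widehat V$ is smooth, radial, compactly supported and non-increasing in $|p|$, with $\widehat V(0)>0$. The rate is $m(p)=|p|^{2s}$ for some $s\in(0,\infty)$. We also allow $m=0$, the static field, and refer to it as $s=\infty$.

\begin{remark}
For $s<\infty$, the field $\omega$ is a stationary solution of a stochastic heat equation with operator $-(-\Delta)^s$ and spatially coloured noise. In $d=2$, each $\omega_t$ is the curl of a mollified fractional Brownian field with Hurst exponent $\alpha$. The end point $d=2$, $\alpha=0$ is the model of Feltes and Weber \cite{FW}.
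\end{remark}

We are interested in the growth of
\[
D(t):=\frac{\E[|X(t)|^2]}{t},
\]
where $\E$ averages over both $\omega$ and $B$. The particle is diffusive if $\alpha+s<1$, see \cite{KO03}. For $\alpha+s>1$ its behaviour is predicted by a self-consistency argument of the kind introduced by Alder and Wainwright \cite{AW}, see \cite[Appendix]{TV}. Up to time $t$, the particle feels as a constant drift those modes which live longer than $t$ and whose wavelength exceeds $|X(t)|$. If $\ell$ is the shortest such wavelength, this drift has size $\ell^{\alpha-1}$. Solving $|X(t)|\approx t\ell^{\alpha-1}$ together with $\ell\approx\max\{t^{1/2s},|X(t)|\}$ gives $\ell\approx t^{1/z}$ and
\begin{equation}\label{prediction}
D(t)\approx t^{\nu},\qquad \nu:=1-\frac{2(1-\alpha)}{z},\qquad z:=\min\{2s,\,2-\alpha\}.
\end{equation}
For $2s\ge2-\alpha$, which we call the \emph{frozen} regime, \eqref{prediction} reads $\E[|X(t)|^2]\approx t^{2/(2-\alpha)}$. This is the prediction of Bouchaud and Georges \cite{BG} for static fields. The phase diagram for time-dependent fields is discussed by Fannjiang \cite{Fa}.

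The borderline case $\alpha=0$ is well understood. In $d=2$, bounds of order $\sqrt{\log t}$, up to $\log\log$ corrections and in the Tauberian sense, were proved in \cite{CHT} for the static field and in \cite{FW} for $s\ge1$. Both papers iterate truncations of the resolvent equation, following \cite{LQSY,Yau}. A quenched invariance principle in the static case is proved in \cite{ABK24}.

Much less is known for $\alpha>0$. Komorowski and Olla \cite{KO02} proved superdiffusivity, with explicit upper and lower bounds on the exponent which do not match for static fields. In that case the first two truncations of the resolvent equation give the exponents $\alpha$ and $\alpha^2$, and $\nu=\alpha/(2-\alpha)$ lies strictly between them. Armstrong, Bou-Rabee and Kuusi \cite{ABK26} obtained the exponent $\nu$, and much more precise information, for static self-similar fields with $\alpha$ sufficiently small. Their renormalisation scheme uses the smallness of $\alpha$. Our first result has no small parameter.

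\begin{theorem}\label{thm:gauss}
Let $d\ge2$, $\alpha\in(0,1)$ and $s\in(1-\alpha,\infty]$, and let $\nu$ be given by \eqref{prediction}. Then
\begin{equation}\label{limsup}
\limsup_{t\to\infty}\ t^{-\nu}D(t)>0 .
\end{equation}
Moreover, there are constants $A,A'>0$ such that the following holds for all sufficiently large $t$.

\noindent If $s\in[1-\frac\alpha2,1]$ or $s=\infty$, then
\begin{equation}\label{alltimes}
\E[|X(t)|^2]\ \ge\ A\,\frac{t^{2/(2-\alpha)}}{\log t}\,.
\end{equation}
If $s\in(1-\alpha,1-\frac\alpha2]$, then
\begin{equation}\label{fast}
A\,t^\nu\le D(t)\le A'\,t^\nu .
\end{equation}
\end{theorem}

The main assertions are \eqref{limsup} in the frozen regime and \eqref{alltimes}. They hold in real time, with no Laplace transform. The upper bound in \eqref{fast} is the classical one. We include it because it shows that the exponent in \eqref{alltimes} is attained at $s=1-\frac\alpha2$, for every $d$ and $\alpha$. For $s>1-\frac\alpha2$ we prove only the lower half of \eqref{prediction} and make no claim about the upper half.

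\medskip

The reason behind \eqref{limsup} is not specific to Gaussian fields. Call a random field $b:\R\times\R^d\to\R^d$ a \emph{stationary incompressible flow} if
\begin{itemize}
\item its law is invariant under space-time shifts, and $\Eb[|b(0,0)|^2]<\infty$;
\item almost surely, $b$ and $\nabla_xb$ are continuous, $\nabla_x\cdot b=0$, and $b$ grows at most linearly in $x$, locally uniformly in $t$.
\end{itemize}
The field $\omega$ has a version with these properties. For $\kappa\ge0$ and $B$ independent of $b$, consider
\begin{equation}\label{sdegen}
\ud X(t)=b(t,X(t))\ud t+\sqrt{2\kappa}\ud B(t),\qquad X(0)=0,
\end{equation}
and define $D(t)$ as before. Fix a smooth, even, compactly supported probability density $\rho$ on $\R\times\R^d$. Set $\rho_{L,T}(t,x):=T^{-1}L^{-d}\rho(t/T,x/L)$ and $b_{L,T}:=\rho_{L,T}*b$.

\begin{theorem}\label{thm:flow}
Let $b$ be a stationary incompressible flow and let $\kappa\ge0$. There is a constant $C$, depending only on $d$, $\rho$, $\kappa$ and $\Eb[|b(0,0)|^2]$, such that for all $L\ge1$ and all $T=2^N$ with $N\in\mathbb N$,
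\begin{equation}\label{flowineq}
\Eb\big[|b_{L,T}(0,0)|\big]\ \le\ C\,\frac LT+\frac CL\Big(1+\sum_{n=0}^ND(2^n)\Big).
\end{equation}
\end{theorem}

This is a rigorous, one-sided form of the scaling argument. Suppose the averaged flow has a speed $u$ much larger than $L/T$. Then the diffusivities up to time $T$ add up to at least the eddy diffusivity $uL$.

\begin{remark}
Let $b$ be any static incompressible flow whose averages at scale $L$ have mean size at least $cL^{\alpha-1}$. Taking $L$ to be a small multiple of $T^{1/(2-\alpha)}$ in \eqref{flowineq} gives $\limsup_{t\to\infty}t^{-2/(2-\alpha)}\E[|X(t)|^2]>0$, even for $\kappa=0$. At $\alpha=0$ the inequality gives no information, so it does not contain the results of \cite{CHT,FW}.
\end{remark}

The same scaling argument predicts that a conserved density with a nonlinear flux spreads like $t^{2/3}$ in one dimension \cite{BKSp,Sp}. Our method makes the lower bound rigorous here too. Let $(\xi_t(x))_{t\ge0,x\in\Z}$ be a process with right-continuous paths, whose law is invariant under shifts of $t$ and $x$. Assume that the variables $\xi_0(x)$, $x\in\Z$, are independent. For a finite set $I\ni0$, let
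\[
\phi_t(x)=\phi(\xi_t(x)),\qquad j_t(x)=j\big((\xi_t(x+y))_{y\in I}\big)
\]
be real observables with finite fourth moments, such that $\E[\phi]=0$ and $\E[\phi^2]=1$. We assume that $\phi$ is conserved with current $j$, that is,
\begin{equation}\label{conserv}
\phi_t(x)-\phi_0(x)=\int_0^t\big(j_r(x-1)-j_r(x)\big)\ud r+M_t(x-1)-M_t(x).
\end{equation}
Here the $M(x)$ are martingales in a filtration to which $\xi$ is adapted, and for finitely supported $(a_x)$,
\begin{equation}\label{mart}
\E\Big[\Big|\sum_xa_x\big(M_t(x)-M_r(x)\big)\Big|^2\Big]\le C|t-r|\sum_xa_x^2 .
\end{equation}
The deterministic case $M=0$ is allowed. Define
\[
v:=\sum_{y\in I}\E[j_0(0)\phi_0(y)],\qquad \hat\jmath:=j-\E[j]-v\phi,\qquad
\Gamma:=\E\Big[\hat\jmath_0(0)\Big(\sum_{y\in I}\phi_0(y)\Big)^2\Big].
\]
When the product measure can be tilted exponentially by $\phi$, the numbers $v$ and $\Gamma$ are the first two derivatives of the mean current with respect to the mean density.

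Let $U$ be uniform on $[0,1)$ and independent of everything else. For $f\in C_c^\infty(\R)$ and $L\ge1$ put
\[
\Phi_t(f):=\frac1{\sqrt L}\sum_{x\in\Z}f\Big(\frac{x-U-vt}L\Big)\phi_t(x),\qquad \Lambda_L(t):=\E\big[(\Phi_t(f)-\Phi_0(f))^2\big].
\]
Thus $\Lambda_L(t)$ measures the damping of a wave of length $L$ in the moving frame. Finally, let $S(x,t):=\E[\phi_t(x)\phi_0(0)]$.

\begin{theorem}\label{thm:kpz}
Assume that $\Gamma\neq0$ and $f\neq0$. There are constants $A,K>0$ such that, for all sufficiently large $L$ and all $N$ with $2^N\ge KL^{3/2}$,
\begin{equation}\label{damping}
\sum_{n=0}^{N-1}\frac{\Lambda_L(2^n)}{2^n}\ \ge\ A\,L^{-3/2}.
\end{equation}
Furthermore, for every $q\in(\frac32,2]$,
\begin{equation}\label{spread}
\limsup_{t\to\infty}\ t^{-2q/3}\sum_{x\in\Z}|x-vt|^q\,|S(x,t)|>0 .
\end{equation}
\end{theorem}

The exponent $2/3$ cannot be improved in general. It is known to be exact for asymmetric exclusion processes \cite{BS,QV07} and for processes with the microscopic concavity property \cite{BKS}. For general lattice gases, the resolvent method bounds the bulk diffusivity from below by $t^{1/4}$ in the Tauberian sense, instead of $t^{1/3}$, see \cite{LQSY,QV13}. Doyon \cite{Do} derived $2/3$ as a lower bound under clustering hypotheses suggested by the expected behaviour. Theorem \ref{thm:kpz} needs no hypothesis on correlations at unequal times.

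\begin{remark}
For attractive particle systems $S\ge0$. The case $q=2$ of \eqref{spread} then says that the bulk diffusivity is at least of order $t^{1/3}$ along a sequence of times. Without attractiveness we do not bound the signed second moment of $S$.

The theorem also covers anharmonic chains in a Gibbs state, for potentials for which the stationary infinite dynamics exists \cite{LLL}. If $\phi$ is a sound mode, then $\Gamma$ is proportional to the self-coupling coefficient computed in \cite{Sp}. Whenever this coefficient is not zero, \eqref{damping} rules out the diffusive sound damping $\Lambda_L(t)\le Ct/L^2$.
\end{remark}

All three theorems start from a slow observable which is correlated with the current. For transport coefficients, this idea was used by Prosen \cite{Pr} and Doyon \cite{Do}. The difficulty is to control how the observable changes in time. We control it by the very displacement that we want to bound from below, through the dyadic decomposition familiar from Young integration \cite{Yo,Gu}. To reach all times in \eqref{alltimes}, we show in addition that the Green--Kubo diffusivity is monotone up to a constant. This step combines a dilation of the field with the variational formula for the resolvent, see \cite{LQSY,KLO}. Comparisons of resolvents through that formula also appear in \cite{Se}.

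\subsection{Structure of the paper}
Section \ref{sec:prelim} contains the stationarity of the environment seen from the particle and the dyadic estimate. In Section \ref{sec:fock} we describe the generator on Fock space and derive the variational bounds. Section \ref{sec:scaling} proves the monotonicity of the Green--Kubo diffusivity and converts it into real-time estimates. Theorems \ref{thm:flow}, \ref{thm:gauss} and \ref{thm:kpz} are proved in Sections \ref{sec:flow}, \ref{sec:gauss} and \ref{sec:kpz}. The first and last of these proofs use only Section \ref{sec:prelim}. Appendix \ref{app} contains two technical lemmas.

\section{Setting and preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the $L^2$ norm of a random variable or vector. The constants $c,C>0$ may change from line to line. They never depend on the scales $t,T,L,N,M$ or $\lambda$.

Let $\theta_{t,x}b:=b(t+\cdot,x+\cdot)$. The next lemma is classical, see \cite{PS,KLO}. It remains true, with the same proof, if $b$ is accompanied by further jointly stationary fields.

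\begin{lemma}\label{lem:stat}
Let $b$ be a stationary incompressible flow and let $X$ solve \eqref{sdegen}. Then the law of $\big(\theta_{t,X(t)}b,\ X(t+\cdot)-X(t)\big)$ does not depend on $t\ge0$.
\end{lemma}

\begin{proof}
Fix the path $B$, and let $X^y$ be the solution started from $y$. After subtracting $\sqrt{2\kappa}B$, equation \eqref{sdegen} is an ordinary differential equation with a divergence-free $C^1$ vector field of linear growth. Hence $y\mapsto X^y(t)$ is a volume-preserving diffeomorphism of $\R^d$. For a bounded functional $F$ and a probability density $\varphi$ on $\R^d$, stationarity gives
\begin{align*}
\Eb[F(\theta_{t,X(t)}b)]&=\int\Eb\big[F(\theta_{t,X(t)}b)\,\varphi(y+X(t))\big]\ud y
=\Eb\int F(\theta_{t,X^y(t)}b)\,\varphi(X^y(t))\ud y\\
&=\Eb\int F(\theta_{t,x}b)\,\varphi(x)\ud x=\Eb[F(b)].
\end{align*}
This holds for every path $B$. So the pair $(\theta_{t,X(t)}b,B(t+\cdot)-B(t))$ has the law of $(b,B)$. The process $X(t+\cdot)-X(t)$ is the solution of \eqref{sdegen} driven by this pair.
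\end{proof}

The following elementary estimate is the basis of all our lower bounds.

\begin{lemma}\label{lem:dyadic}
Let $(G_t)_{t\ge0}$ and $(Y_t)_{t\ge0}$ be square-integrable processes with values in the same Euclidean space, with $Y_0=0$. Assume that, for each $r\ge0$, the law of $(G_t,Y_{t+r}-Y_t)$ does not depend on $t$. Then, for every $N\in\mathbb N$,
\begin{equation}\label{dyadic}
\big|\E[G_0\cdot Y_1]\big|\le\frac{\|G_0\|\,\|Y_{2^N}\|}{2^N}+\frac12\sum_{n=0}^{N-1}\frac{\|G_{2^n}-G_0\|\,\|Y_{2^n}\|}{2^n}.
\end{equation}
\end{lemma}

\begin{proof}
Set $J(\tau):=\tau^{-1}\E[G_0\cdot Y_\tau]$. By assumption, $\tau J(\tau)=\E[G_\tau\cdot(Y_{2\tau}-Y_\tau)]$. By definition, $2\tau J(2\tau)=\tau J(\tau)+\E[G_0\cdot(Y_{2\tau}-Y_\tau)]$. Therefore
\[
J(\tau)-J(2\tau)=\frac1{2\tau}\,\E\big[(G_\tau-G_0)\cdot(Y_{2\tau}-Y_\tau)\big].
\]
Sum over $\tau=1,2,\dots,2^{N-1}$, and use the Cauchy--Schwarz inequality and $\|Y_{2\tau}-Y_\tau\|=\|Y_\tau\|$.
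\end{proof}

We now return to the Gaussian model. The environment seen from the particle, $\eta_t:=\omega_t(X(t)+\cdot)$, is a Markov process, and it is stationary by Lemma \ref{lem:stat}. With $\V(\omega):=\omega(0)=(\V_1,\dots,\V_d)$, we have
\[
X_1(t)=Z(t)+\sqrt2B_1(t),\qquad Z(t):=\int_0^t\V_1(\eta_r)\ud r .
\]
By rotational invariance, $\E[|X(t)|^2]=d\,\E[X_1(t)^2]$. Hence
\begin{equation}\label{DZ}
c\,\frac{\|Z(t)\|^2}t-C\le D(t)\le C\,\frac{\|Z(t)\|^2}t+C .
\end{equation}
Let $\mu$ be the spectral measure of the stationary process $\V_1(\eta_t)$. The Green--Kubo diffusivity at frequency $\lambda>0$ is
\begin{equation}\label{GK}
\Dg(\lambda):=\int_0^\infty e^{-\lambda t}\,\E[\V_1(\eta_t)\V_1(\eta_0)]\ud t=\int_\R\frac{\lambda}{\lambda^2+\zeta^2}\,\mu(\mathrm d\zeta).
\end{equation}
The second expression shows that $\Dg>0$, and that multiplying $\lambda$ by $K^{\pm1}$, with $K\ge1$, changes $\Dg(\lambda)$ by a factor of at most $K$. Moreover,
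\begin{equation}\label{Zspec}
\|Z(t)\|^2=\int_\R\frac{2(1-\cos\zeta t)}{\zeta^2}\,\mu(\mathrm d\zeta)\le5t\,\Dg(1/t),
\end{equation}
because the integrand is at most $\min\{t^2,4\zeta^{-2}\}\le5/(t^{-2}+\zeta^2)$.

\section{Operators on Fock space}\label{sec:fock}

In the next section we will rescale the field and split it in two. We therefore allow a slightly larger class of models here. The environment is a pair $(\omega',\omega'')$ of independent fields with covariances of the form \eqref{cov}. Their cut-offs are bounded, non-negative, radial and compactly supported, and the second one may vanish. Both fields have rate $\vartheta m(p)$, for some $\vartheta>0$. The drift is $\omega'+\omega''$, and the noise is $\sqrt{2\kappa}B$ with $\kappa>0$. We put $\V:=\omega'(0)+\omega''(0)$ and define $\eta_t$ and $\Dg$ as before.

Let $\Pb$ be the law of the environment at a fixed time, and let $L^2(\Pb)=\bigoplus_{n\ge0}H_n$ be the Wiener chaos decomposition. We write $\lb\cdot,\cdot\rb$ for the scalar product, $P_n$ for the projection onto $\bigoplus_{k\le n}H_k$, and $\Co:=\bigcup_nP_nL^2(\Pb)$.

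Let $\nabla=(\partial_1,\dots,\partial_d)$ be the generators of the spatial shifts, and let $\Delta=\sum_i\partial_i^2$. Let $\Lg_0$ be the generator of the environment for $\vartheta=1$. On the Fourier kernel of an element of $H_n$, these operators act as the multipliers
\[
\nabla\ \leftrightarrow\ \iota\sum_{k=1}^np_k,\qquad
-\Delta\ \leftrightarrow\ \Big|\sum_{k=1}^np_k\Big|^2,\qquad
-\Lg_0\ \leftrightarrow\ \sum_{k=1}^nm(p_k).
\]
They commute, and they are bounded on each $H_n$ because the cut-offs have compact support.

The operator $\A:=\V\cdot\nabla$ is antisymmetric on $\Co$, since $\nabla\cdot\V=0$. It maps $H_n$ into $H_{n-1}\oplus H_{n+1}$. Its component $\A_+:H_n\to H_{n+1}$ satisfies the usual bound for creation operators,
\begin{equation}\label{creation}
\|\A_+\psi\|\le C\sqrt{n+1}\,\|\nabla\psi\|,\qquad\psi\in H_n .
\end{equation}
By It\^o's formula, the generator of $\eta_t$ in $L^2(\Pb)$ acts on polynomials in finitely many values of the field as
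\begin{equation}\label{generator}
\Lg=\vartheta\Lg_0+\kappa\Delta+\A ,
\end{equation}
see \cite[Section 3]{FW} and \cite[Chapter 12]{KLO}. The generator is closed and the right-hand side is bounded on each $P_nL^2(\Pb)$, so \eqref{generator} holds on $\Co$. By \eqref{GK}, $\Dg(\lambda)=\lb\V_1,(\lambda-\Lg)^{-1}\V_1\rb$.

For $\lambda>0$, set $\Sg:=\lambda-\kappa\Delta-\vartheta\Lg_0$ and $\|f\|_{\Sg^{\pm1}}^2:=\lb f,\Sg^{\pm1}f\rb$. We use the variational formula in the following form.

\begin{lemma}\label{lem:var}
Let
\[
\mathcal Q(\lambda):=\sup_{f\in\Co\setminus\{0\}}\ \frac{\lb\V_1,f\rb^2}{\big(\|f\|_{\Sg}+\|\A f\|_{\Sg^{-1}}\big)^2}.
\]
Then $\mathcal Q(\lambda)\le\Dg(\lambda)\le2\mathcal Q(\lambda)$ and $\Dg(\lambda)\le\|\V_1\|_{\Sg^{-1}}^2$.
\end{lemma}

\begin{proof}
For $n\ge1$, the operator $P_n(\Sg-\A)$ is bounded and coercive on $P_nL^2(\Pb)$. So there is $u_n\in P_nL^2(\Pb)$ with $P_n(\Sg-\A)u_n=\V_1$. Testing with $u_n$ and using the Cauchy--Schwarz inequality, we get
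\begin{equation}\label{energy}
\|u_n\|_{\Sg}^2=\lb\V_1,u_n\rb\le\|\V_1\|_{\Sg^{-1}}^2 .
\end{equation}
Testing with $f\in P_{n-1}L^2(\Pb)$ gives
\begin{equation}\label{weak}
\lb u_n,(\Sg+\A)f\rb=\lb\V_1,f\rb .
\end{equation}
By \eqref{energy}, the sequence $u_n$ is bounded in $L^2(\Pb)$. Each weak limit point satisfies \eqref{weak} for all $f\in\Co$, so it equals $(\lambda-\Lg)^{-1}\V_1$ by Lemma \ref{lem:unique}. Hence $\lb\V_1,u_n\rb\to\Dg(\lambda)$, and \eqref{energy} gives the last claim.

By \eqref{energy} and \eqref{weak},
\[
|\lb\V_1,f\rb|\le\lb\V_1,u_n\rb^{1/2}\big(\|f\|_{\Sg}+\|\A f\|_{\Sg^{-1}}\big).
\]
Letting $n\to\infty$ proves $\mathcal Q\le\Dg$.

For the converse, let $n$ be even. Write $u_n=f+h$, where $f$ collects the chaoses of odd order and $h$ those of even order. Since $\A f\in P_nL^2(\Pb)$, the even part of the equation for $u_n$ is $\Sg h=\A f$. Therefore
\[
\|f\|_{\Sg}^2+\|\A f\|_{\Sg^{-1}}^2=\|u_n\|_{\Sg}^2=\lb\V_1,u_n\rb=\lb\V_1,f\rb .
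\]
It follows that $2\mathcal Q\ge\lb\V_1,u_n\rb$, and we let $n\to\infty$.
\end{proof}

\section{Scaling analysis of the resolvent equation}\label{sec:scaling}

From now on, $\Dg$ refers to the model \eqref{sde}--\eqref{cov}.

\begin{proposition}\label{prop:mono}
Let $s\in[1-\frac\alpha2,1]$ or $s=\infty$. There is $c_0\in(0,1]$ such that
\begin{equation}\label{mono}
\Dg(\lambda')\ge c_0\,\Dg(\lambda)\qquad\text{whenever }0<\lambda'\le\lambda\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $M:=(\lambda/\lambda')^{1/(2-\alpha)}\ge1$. We dilate the model by the factor $M$, and use a near-optimal test function for the dilated model as a test function for the original one.

The process $MX(t/M^{2-\alpha})$ solves an equation of the form \eqref{sdegen}, with $\kappa=M^\alpha$ and drift $M^{\alpha-1}\omega_{t/M^{2-\alpha}}(x/M)$. A change of variables in \eqref{cov} shows that this drift has cut-off $\widehat V(Mp)$ and rate $\vartheta m(p)$, where $\vartheta=M^{2s-2+\alpha}$. In the static case we take $\vartheta=1$. The assumption on $s$ gives
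\begin{equation}\label{theta}
1\le\vartheta\le M^\alpha .
\end{equation}
By \eqref{GK}, the Green--Kubo diffusivity of the dilated model at frequency $\lambda'$ equals $M^\alpha\Dg(\lambda)$.

Since $\widehat V$ is radially non-increasing, we can realise the original field as $\omega=\omega'+\omega''$, with independent summands whose cut-offs are $\widehat V(Mp)$ and $\widehat V(p)-\widehat V(Mp)$. At a fixed time, $\omega'$ has the law of the dilated drift. Write $\V=\V'+\V''$ and $\A=\A'+\A''$ accordingly, and put
\[
\Sg:=\lambda'-\Delta-\Lg_0,\qquad\widetilde\Sg:=\lambda'-M^\alpha\Delta-\vartheta\Lg_0 .
\]
These operators commute and preserve the functions of $\omega'$. By \eqref{theta},
\begin{equation}\label{compare}
\Sg\le\widetilde\Sg\le M^\alpha\Sg,\qquad -M^\alpha\Delta\le\widetilde\Sg .
\end{equation}
Apply Lemma \ref{lem:var} to the dilated model. It provides $f\in\Co$, depending only on $\omega'$, such that
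\[
\|f\|_{\widetilde\Sg}+\|\A'f\|_{\widetilde\Sg^{-1}}=1,\qquad\lb\V_1',f\rb^2\ge\tfrac14M^\alpha\Dg(\lambda).
\]
By independence, $\lb\V_1,f\rb=\lb\V_1',f\rb$. By \eqref{compare},
\[
\|f\|_{\Sg}\le1,\qquad\|\A'f\|_{\Sg^{-1}}\le M^{\alpha/2},\qquad\|\nabla f\|\le M^{-\alpha/2}.
\]

It remains to estimate $\A''f$. Consider the stream matrix $k_{ij}:=\Delta^{-1}(\partial_i\V''_j-\partial_j\V''_i)$. Because $\widehat V$ is smooth and radial, $\widehat V(p)-\widehat V(Mp)\le C\min\{1,M^2|p|^2\}$. Hence $k$ is well defined in the first chaos, and
\[
\|k\|^2\le C\int_{\R^d}\frac{\min\{1,M^2|p|^2\}}{|p|^{d+2\alpha}}\ud p= CM^{2\alpha}.
\]
The integral converges because $0<\alpha<1$. The matrix $k$ is antisymmetric and $\sum_i\partial_ik_{ij}=\V_j''$, so $\A''f=\nabla\cdot(k\nabla f)$. Now use $\Sg\ge-\Delta$, and then the independence of $k$ and $\nabla f$:
\[
\|\A''f\|_{\Sg^{-1}}\le\|k\nabla f\|\le\|k\|\,\|\nabla f\|\le CM^{\alpha/2}.
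\]
Altogether, $\|f\|_{\Sg}+\|\A f\|_{\Sg^{-1}}\le CM^{\alpha/2}$. Lemma \ref{lem:var}, applied to the pair $(\omega',\omega'')$ with $\kappa=\vartheta=1$, gives
\[
\Dg(\lambda')\ge cM^{-\alpha}\lb\V_1,f\rb^2\ge c\,\Dg(\lambda).\qedhere
\]
\end{proof}

Monotonicity is what allows us to invert the Laplace transform.

\begin{lemma}\label{lem:tauber}
If \eqref{mono} holds for some $c_0\in(0,1]$, then $\|Z(t)\|^2\ge\frac{c_0^2}{16}\,t\,\Dg(1/t)$ for all $t\ge1$.
\end{lemma}

\begin{proof}
Let $K:=4/c_0$ and $\lambda:=1/(Kt)$. For $|\zeta|>1/t$ we have
\[
\frac\lambda{\lambda^2+\zeta^2}\le\frac2K\,\frac{t^{-1}}{t^{-2}+\zeta^2}.
\]
Splitting the integral in \eqref{GK} at $|\zeta|=1/t$, we obtain
\[
c_0\,\Dg(1/t)\le\Dg(\lambda)\le Kt\,\mu\big([-1/t,1/t]\big)+\frac{c_0}2\,\Dg(1/t).
\]
Hence $\mu([-1/t,1/t])\ge c_0^2\,\Dg(1/t)/(8t)$. On this interval, the integrand in \eqref{Zspec} is at least $t^2/2$.
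\end{proof}

\section{Proof of Theorem \ref{thm:flow}}\label{sec:flow}

Let $e:=b_{L,T}/|b_{L,T}|$, with $e:=0$ where $b_{L,T}$ vanishes, and set $g:=\rho_{L,T}*e$. The field $g$ is a stationary functional of $b$, and it satisfies the deterministic bounds
\begin{equation}\label{gbounds}
|g|\le1,\qquad|\nabla_xg|\le C/L,\qquad|\partial_tg|\le C/T .
\end{equation}
Since $\rho$ is even, stationarity lets us move the convolution from $e$ to $b$:
\begin{equation}\label{overlap}
\Eb[g(0,0)\cdot b(0,0)]=\Eb[e(0,0)\cdot b_{L,T}(0,0)]=\Eb\big[|b_{L,T}(0,0)|\big]=:u .
\end{equation}
We apply Lemma \ref{lem:dyadic} with $G_t:=g(t,X(t))$ and $Y_t:=X(t)$. Its hypothesis holds by Lemma \ref{lem:stat}. By \eqref{gbounds},
\begin{equation}\label{Ginc}
\|G_t-G_0\|\le C\Big(\frac{\|X(t)\|}L+\frac tT\Big).
\end{equation}

We first bound the left-hand side of \eqref{dyadic} from below. Lemma \ref{lem:stat} gives $\|b(r,X(r))\|=\|b(0,0)\|$, and therefore $\|X(r)\|\le C$ for $r\le1$. Together with \eqref{overlap}, it also gives $\E[G_r\cdot b(r,X(r))]=u$. As $G_0$ is independent of $B$, \eqref{Ginc} yields
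\[
\E[G_0\cdot X(1)]=\int_0^1\E[G_0\cdot b(r,X(r))]\ud r\ \ge\ u-C\Big(\frac1L+\frac1T\Big).
\]
Next, insert \eqref{Ginc} and $\|X(t)\|^2=tD(t)$ into the right-hand side of \eqref{dyadic}. We find
\[
u\le C\Big(\frac1L+\frac1T\Big)+C\sum_{n=0}^N\Big(\frac{D(2^n)}L+\frac{\sqrt{2^nD(2^n)}}T\Big).
\]
Finally,
\[
\frac{\sqrt{2^nD(2^n)}}T\le\frac{D(2^n)}L+\frac{2^nL}{T^2},\qquad\sum_{n=0}^N\frac{2^nL}{T^2}\le\frac{2L}T,\qquad\frac1T\le\frac LT .
\]
This proves \eqref{flowineq}.\qed

\section{Proof of Theorem \ref{thm:gauss}}\label{sec:gauss}

The assumption $s>1-\alpha$ gives $2-2\alpha<z\le2-\alpha$, so $\nu>0$. Let $T=2^N$ and $\ell:=T^{1/z}$. We claim that
\begin{equation}\label{speed}
\Eb\big[|\omega_{L,T}(0,0)|\big]\ge c_1\ell^{\alpha-1}\qquad\text{for all }1\le L\le\ell .
\end{equation}
Let $\pi_p$ be the Cauchy distribution with scale $m(p)$, or the Dirac mass at $0$ if $m=0$. By \eqref{cov},
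\[
\|\omega_{L,T}(0,0)\|^2=(d-1)\int_{\R^d}\int_\R|\widehat\rho(T\zeta,Lp)|^2\,\pi_p(\mathrm d\zeta)\,\frac{\widehat V(p)}{|p|^{d-2+2\alpha}}\ud p .
\]
Choose $\delta\in(0,1]$ such that $|\widehat\rho(\zeta,p)|\ge\frac12$ and $\widehat V(p)\ge\frac12\widehat V(0)$ whenever $|\zeta|,|p|\le\delta$. If $|p|\le\delta/\ell$, then $L|p|\le\delta$. For such $p$ we also have $m(p)\le1/T$, because $2s\ge z$. Hence $\pi_p([-\delta/T,\delta/T])\ge\frac2\pi\arctan\delta$. Integrating over these $p$ gives $\|\omega_{L,T}(0,0)\|^2\ge c\,\ell^{2\alpha-2}$. The $L^1$ and $L^2$ norms of a Gaussian vector are comparable, so \eqref{speed} follows.

Now take
\[
L:=\varepsilon T\ell^{\alpha-1}=\varepsilon\,\ell^{z+\alpha-1},\qquad\varepsilon\in(0,1].
\]
Since $0<z+\alpha-1\le1$, we have $1\le L\le\ell$ for large $N$. Fix $\varepsilon$ so small that the term $CL/T$ in \eqref{flowineq} is at most $\frac12c_1\ell^{\alpha-1}$. Because $T\ell^{2\alpha-2}=T^\nu$, Theorem \ref{thm:flow} gives
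\begin{equation}\label{sumD}
\sum_{n=0}^ND(2^n)\ge c\,2^{N\nu}\qquad\text{for all large }N .
\end{equation}
If $D(2^n)=o(2^{n\nu})$, the left-hand side would be $o(2^{N\nu})$. This proves \eqref{limsup}.

By \eqref{DZ} and \eqref{Zspec}, $D(2^n)\le C+C\,\Dg(2^{-n})$. So \eqref{sumD} implies
\begin{equation}\label{sumGK}
\sum_{n=0}^N\Dg(2^{-n})\ge c\,2^{N\nu}\qquad\text{for all large }N .
\end{equation}

Suppose that $s\in[1-\frac\alpha2,1]$ or $s=\infty$, so that $\nu=\alpha/(2-\alpha)$. Given a large $t$, choose $N$ with $2^N\le t<2^{N+1}$. By Proposition \ref{prop:mono}, each term in \eqref{sumGK} is at most $c_0^{-1}\Dg(1/t)$. Hence $\Dg(1/t)\ge c\,t^\nu/\log t$. Lemma \ref{lem:tauber} and \eqref{DZ} now give $D(t)\ge c\,t^\nu/\log t-C$, which proves \eqref{alltimes}.

Suppose finally that $s\in(1-\alpha,1-\frac\alpha2]$, so that $\nu=1-(1-\alpha)/s$. The last claim of Lemma \ref{lem:var} gives
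\[
\Dg(\lambda)\le C\int_0^\infty\frac{r^{1-2\alpha}}{\lambda+r^{2s}}\ud r=C\lambda^{-\nu}.
\]
With \eqref{DZ} and \eqref{Zspec}, this is the upper bound in \eqref{fast}. It also shows that, for a sufficiently large constant $n_0$, the terms with $n\le N-n_0$ contribute at most half of the lower bound in \eqref{sumGK}. The remaining $n_0$ terms are comparable to $\Dg(2^{-N})$, by the observation after \eqref{GK}. Therefore $\Dg(\lambda)$ is comparable to $\lambda^{-\nu}$ on $(0,1]$. In particular \eqref{mono} holds, and Lemma \ref{lem:tauber} and \eqref{DZ} give the lower bound in \eqref{fast}.\qed

\section{Proof of Theorem \ref{thm:kpz}}\label{sec:kpz}

The variable $U+vt$ is uniform modulo $1$, and the law of $\xi$ is invariant under shifts. So the processes $\Phi_t(h)$, $h\in C_c^\infty(\R)$, are jointly stationary in $t$. For the same reason, replacing $h$ by a translate does not change the law of the process $\Phi(h)$.

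Write $y_x(r):=(x-U-vr)/L$. From \eqref{conserv} and summation by parts,
\begin{equation}\label{semimart}
\Phi_t(h)-\Phi_0(h)=\int_0^tQ_r(h)\ud r+\mathcal M_t(h),
\end{equation}
where
\[
Q_r(h):=L^{-1/2}\sum_x\Big(h\big(y_x(r)+\tfrac1L\big)-h\big(y_x(r)\big)\Big)\big(j_r(x)-\E[j]\big)-vL^{-3/2}\sum_xh'\big(y_x(r)\big)\phi_r(x).
\]
We subtracted $\E[j]$ using that the differences of $h$ sum to zero. The term $\mathcal M(h)$ is a martingale, and \eqref{mart} gives $\|\mathcal M_t(h)\|^2\le Ct/L^2$. The process $Q(h)$ is jointly stationary with the fields $\Phi$. At a fixed time, each sum has $O(L)$ centred terms with finite range of dependence. Together with Taylor's formula, this gives
\begin{equation}\label{Qbounds}
\|Q_r(h)\|\le\frac CL,\qquad\Big\|Q_0(h)-L^{-3/2}\sum_xh'\big(y_x(0)\big)\hat\jmath_0(x)\Big\|\le\frac C{L^2}.
\end{equation}
In particular,
\begin{equation}\label{apriori}
\Lambda_L(t)\le C(t+t^2)/L^2 .
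\end{equation}

We choose $h$ to be a translate of $f$ such that $\int h'f^2\neq0$. Such a translate exists. Indeed, the function $a\mapsto\int f(y-a)f(y)^2\ud y$ has compact support. It is not identically zero, since its Fourier transform is a product of two non-zero entire functions. So its derivative does not vanish everywhere.

Apply Lemma \ref{lem:dyadic} with
\[
G_t:=\cos\Phi_t(f),\qquad Y_t:=\Phi_t(h)-\Phi_0(h).
\]
We have $|G_t|\le1$, $\|G_t-G_0\|^2\le\Lambda_L(t)$ and $\|Y_t\|^2=\Lambda_L(t)\le4\int f^2$. Hence
\begin{equation}\label{kpzdyadic}
|\E[G_0Y_1]|\le\frac C{2^N}+\frac12\sum_{n=0}^{N-1}\frac{\Lambda_L(2^n)}{2^n}.
\end{equation}
The martingale in \eqref{semimart} is uncorrelated with $G_0$. By stationarity, \eqref{Qbounds} and \eqref{apriori},
\[
\E[G_0Y_1]=\int_0^1\E[G_0Q_r(h)]\ud r=\E[G_0Q_0(h)]-\int_0^1\E[(G_r-G_0)Q_r(h)]\ud r=\E[G_0Q_0(h)]+O(L^{-2}).
\]
The remaining expectation involves only the product measure. By \eqref{Qbounds} and Lemma \ref{lem:static},
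\[
\lim_{L\to\infty}L^{3/2}\,\E[G_0Y_1]=-\frac\Gamma2\,e^{-\frac12\int f^2}\int h'f^2\neq0 .
\]
If $2^N\ge KL^{3/2}$ with $K$ large, the first term on the right of \eqref{kpzdyadic} is at most half of the left-hand side, for all large $L$. This proves \eqref{damping}.

We turn to \eqref{spread}. Let $W(t):=\sum_x|x-vt|^q|S(x,t)|$, and suppose for contradiction that $W(t)=o(t^{2q/3})$. In particular, there is $n_0$ such that $W(t)$ is finite for $t\ge2^{n_0}$. Set $F(a):=\int f(y+a)f(y)\ud y$. Averaging over $U$ gives
\[
\Lambda_L(t)=2F(0)-2\sum_xS(x,t)\,F\Big(\frac{x-vt}L\Big).
\]
Fix $t\ge2^{n_0}$ and let $L\to\infty$. By \eqref{apriori} and dominated convergence, $\sum_xS(x,t)=1$. The function $F$ is smooth, even and bounded, so $|F(0)-F(a)|\le C|a|^q$. Therefore
\[
\Lambda_L(t)=2\sum_xS(x,t)\Big(F(0)-F\Big(\frac{x-vt}L\Big)\Big)\le CL^{-q}\,W(t).
\]
Take $L:=(2^N/K)^{2/3}$ in \eqref{damping}. The terms with $n<n_0$ contribute $O(L^{-2})$, by \eqref{apriori}. Since $2q/3>1$, the other terms contribute at most
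\[
CL^{-q}\sum_{n=n_0}^{N-1}2^{-n}W(2^n)=L^{-q}\,o\big(2^{N(2q/3-1)}\big)=o(L^{-3/2}).
\]
This contradicts \eqref{damping}, and \eqref{spread} follows.\qed

\appendix
\section{Technical lemmas}\label{app}

The first lemma is set in the framework of Section \ref{sec:fock}. Results of this type can be found in \cite[Chapter 12]{KLO}.

\begin{lemma}\label{lem:unique}
For $\lambda>0$, the function $u=(\lambda-\Lg)^{-1}\V_1$ is the only element of $L^2(\Pb)$ such that $\lb u,(\Sg+\A)f\rb=\lb\V_1,f\rb$ for all $f\in\Co$.
\end{lemma}

\begin{proof}
We first show, for either choice of sign, that $w\in L^2(\Pb)$ vanishes if $\lb w,(\Sg\pm\A)f\rb=0$ for all $f\in\Co$. Write $w=\sum_nw_n$ with $w_n\in H_n$, and let $E_n:=\|P_nw\|_{\Sg}^2$. Take $f=P_nw$. Antisymmetry of $\A$ and \eqref{creation} give
\[
E_n^2=\lb w_{n+1},\A_+w_n\rb^2\le C(n+1)\,\|w_{n+1}\|^2\,(E_n-E_{n-1}).
\]
If $w\ne0$, then $E_{n-1}>0$ for all large $n$, and
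\[
\frac1{E_{n-1}}-\frac1{E_n}\ge\frac{E_n-E_{n-1}}{E_n^2}\ge\frac1{C(n+1)\|w_{n+1}\|^2}.
\]
The left-hand side is bounded. The right-hand side is unbounded, because $\sum_n\|w_n\|^2<\infty$. Hence $w=0$.

The plus sign gives uniqueness. The minus sign shows that $(\lambda-\Lg)\Co$ is dense. So there are $f_n\in\Co$ with $(\Sg-\A)f_n\to\V_1$, and then $f_n\to u$. Passing to the limit in $\lb f_n,(\Sg+\A)f\rb=\lb(\Sg-\A)f_n,f\rb$ shows that $u$ satisfies the identity.
\end{proof}

The second lemma is the equilibrium computation used in Section \ref{sec:kpz}.

\begin{lemma}\label{lem:static}
For $f,h\in C_c^\infty(\R)$ and $y_x:=(x-U)/L$,
\[
\lim_{L\to\infty}\ \E\Big[e^{\iota\Phi_0(f)}\sum_xh'(y_x)\,\hat\jmath_0(x)\Big]=-\frac\Gamma2\,e^{-\frac12\int f^2}\int h'f^2 .
\]
\end{lemma}

\begin{proof}
We condition on $U$. All the estimates below are uniform in $U$ and $x$. Split $\Phi_0(f)=\Phi^{\rm in}+\Phi^{\rm out}$, where $\Phi^{\rm in}$ contains the sites of $x+I$. Then $\Phi^{\rm out}$ is independent of $(\Phi^{\rm in},\hat\jmath_0(x))$. By the central limit theorem, $\E[e^{\iota\Phi^{\rm out}}]\to e^{-\frac12\int f^2}$. Moreover,
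\[
\Phi^{\rm in}=L^{-1/2}f(y_x)\,\Sigma+O(L^{-3/2})\quad\text{in }L^4,\qquad\Sigma:=\sum_{y\in x+I}\phi_0(y).
\]
By the definitions of $\hat\jmath$, $v$ and $\Gamma$,
\[
\E[\hat\jmath_0(x)]=0,\qquad\E[\hat\jmath_0(x)\,\Sigma]=0,\qquad\E[\hat\jmath_0(x)\,\Sigma^2]=\Gamma .
\]
Expand the exponential to second order. The fourth moments control the remainder, and we obtain
\[
\E\big[e^{\iota\Phi^{\rm in}}\,\hat\jmath_0(x)\big]=-\frac\Gamma{2L}f(y_x)^2+O(L^{-3/2}).
\]
Only $O(L)$ sites $x$ contribute to the sum in the statement, and the main terms form a Riemann sum for the stated limit.
\end{proof}

\end{document}
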